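\documentclass[reqno,centertags,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title{The Anderson Model on Recurrent Graphs and on Graphs with Dimension Less than Two}
\author{Claude}
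\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Anderson model with a Gaussian potential of any strength has no absolutely continuous spectrum on any recurrent graph of bounded degree. If the dimension of the graph is less than two, the spectrum is pure point. On a wire with $W$ channels, the localization length is at most $CW\log^3W$.
\end{abstract}

\section{Introduction}

This paper asks on which graphs an arbitrarily weak random potential destroys extended states. It does so on $\bbZ$ (see \cite{carmona}), and it does not on the Bethe lattice \cite{klein}. Breuer \cite{breuer} proved complete localization on a family of trees that lie between these two and have polynomial volume growth of arbitrary degree. His proof uses long one-dimensional segments and the uniqueness of paths in a tree.

When the graph has loops, finite dimension is not enough. Thouless \cite{thouless} argued that a sample localizes once its electrical resistance is large, and the scaling theory of \cite{aalr} makes two the critical dimension. For the uniform distribution, two recent preprints of OpenAI prove pure point spectrum on $\bbZ^2$ at every disorder \cite{oai2} and absolutely continuous spectrum on $\bbZ^d$, $d\ge3$, at weak disorder \cite{oai3}. Sadel \cite{sadel} had found a transition at dimension two on antitrees, whose degrees are unbounded. For general graphs, the localization theorems that we know require strong disorder or extreme energies \cite{am,tautenhahn,swz}. We show here that the insulating half of the physical picture holds on every graph of bounded degree, with no symmetry, planarity or doubling assumption. The quantity that governs it is the effective resistance.

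We need some terminology. Let $\Gamma$ be an infinite connected graph with degrees at most $D$ and a root $O$. We write $d(x,y)$ for the graph distance, $|x|=d(x,O)$, $B(x,r)$ for the closed ball, and $B(r)=B(O,r)$. As in \cite{breuer}, the \emph{dimension} of $\Gamma$ is the growth exponent
\[
\limsup_{r\to\infty}\frac{\log\#B(r)}{\log r}.
\]
The \emph{conductance} between disjoint sets of vertices $\calL$ and $\calR$ is
\[
\calC(\calL,\calR)=\inf\{\calD(u): u|_\calL=0,\ u|_\calR=1\},\qquad
\calD(u)=\sum_{\text{edges }xy}(u(x)-u(y))^2 .
\]
Put $R(r)=1/\calC(\{O\},\Gamma\setminus B(r))$. The simple random walk on $\Gamma$ is recurrent if and only if $R(r)\to\infty$.

The Anderson model on $\Gamma$ with coupling constant $\lambda>0$ is
\[
H_{\omega,\lambda}=\Delta+U+\lambda V_\omega .
\]
Here $\Delta$ is the adjacency operator and $U$ is a fixed bounded real potential, so both of the usual Laplacians are allowed. The $V_\omega(x)$ are i.i.d.\ with density $\rho$. Our standing assumptions are:

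(i) $\rho$ is positive and locally Lipschitz, and $|\rho'(v)|\le C(1+|v|)^A\rho(v)$ for some $A\ge0$;

(ii) all moments of $\rho$ are finite.

\noindent They hold for the Gaussian density, and for densities proportional to $\exp(-(1+v^2)^p)$ with any $p>0$. Localization will be measured by the eigenfunction correlator
\[
\Phi(x,y;I)=\sup\big\{|\langle\delta_x,F(H_{\omega,\lambda})\delta_y\rangle| : F\text{ Borel},\ |F|\le\one_I\big\}.
\]

Our main results are the following.

\begin{theorem}\label{recurrent}
If $\Gamma$ is recurrent, then for every $\lambda>0$ the operator $H_{\omega,\lambda}$ almost surely has no absolutely continuous spectrum.
\end{theorem}

\begin{theorem}\label{localization}
Suppose that $R(r)/\log^4\#B(r)\to\infty$. This is the case if the dimension of $\Gamma$ is less than two. Then for every $\lambda>0$ the operator $H_{\omega,\lambda}$ almost surely has only pure point spectrum. For every vertex $x$ and bounded open interval $I$ there are $C,c>0$ such that
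\begin{equation}\label{decay}
\bbE\,\Phi(x,y;I)\le C\exp\Big(-\frac{c\,R(r)}{\log^3\#B(r)}\Big),\qquad |y|=r+1\ge2 .
\end{equation}
\end{theorem}

\begin{theorem}\label{wire}
Let $\Gamma=\bbZ\times F$, where $F$ is a connected graph with $W\ge2$ vertices, and let $x_1$ denote the $\bbZ$-coordinate of $x$. For every $\lambda>0$ and bounded open interval $I$,
\[
\bbE\,\Phi(x,y;I)\le CW^C\exp\Big(-\frac{c\,|x_1-y_1|}{W\log^3W}\Big),
\]
where $C,c>0$ depend only on $D,\lambda,\rho,\|U\|_\infty$ and $I$.
\end{theorem}

\begin{remarks}
1. The test function $\min(1,|x|/(r+1))$ gives $R(r)\ge r^2/(D\,\#B(r))$. So Theorem \ref{localization} applies whenever $\#B(r)\le r^2/\log^5r$ for large $r$. In dimension $d<2$, \eqref{decay} gives decay like $\exp(-|y|^\beta)$ for every $\beta<2-d$. This bounds the time evolution uniformly in time, and it shows that the eigenspaces are spanned by functions with the same decay.

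2. Theorem \ref{recurrent} covers all graphs of at most quadratic growth, and the distributional limits of finite planar graphs of bounded degree \cite{bs}. One cannot expect pure point spectrum from recurrence alone: Aizenman and Warzel \cite{canopy} found single-ended, hence recurrent, trees on which the Anderson model has singular continuous spectrum.

3. Thouless's argument predicts a localization length of order $W$ for a wire, and Theorem \ref{wire} gives this upper bound up to the logarithm. The best earlier bound known to us, for strips, is Bourgain's \cite{bourgain}. It is roughly exponential in $W$.

4. Our proof needs large values of the potential, so bounded distributions are not covered. It also does not give pure point spectrum at exactly quadratic growth. On $\bbZ^2$, and on the trees of \cite{breuer}, the conclusions of \cite{oai2} and \cite{breuer} are stronger than ours.
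\end{remarks}

All three theorems come from one inequality, Theorem \ref{ohm} below. It says that the mean quantum transmission through a disordered piece of any graph is at most a constant times its classical conductance, whatever is attached at the two ends. To prove it we make the potential absorbing and remove the absorption gradually. An absorbing site acts as a voltage probe in the sense of B\"uttiker \cite{buttiker}, and replacing it by a Cauchy variable cannot increase the mean Dirichlet form of the transmission probabilities (compare \cite{pilgram}). This comparison, its version for a truncated Cauchy law, and the strategy of thinning out probes placed in rare resonant cells are the basis of \cite{oai2}. Lemmas \ref{onesite} and \ref{cauchy} are forms of lemmas in that paper.

The cells of \cite{oai2} are built for the square lattice. Ours are cavities surrounded by high walls, which exist on any graph, and we show that waves couple to them by an argument that uses only the bound on the degrees. We also let the absorption taper off in space, which makes the estimate uniform in the two ends. This uniformity allows us to adapt a probe at the origin to the part of the sample already seen, and so to turn Ohm's law into exponential decay.

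\section{Proof of Theorems \ref{recurrent}--\ref{wire}}

The density of $\lambda V_\omega(x)$ again satisfies (i) and (ii), so we take $\lambda=1$ and write $V_x=V_\omega(x)$. Fix an energy $E$ in a bounded interval. Constants $C,c$ depend only on this interval and on $D,\rho,\|U\|_\infty$. By (i), $\rho$ varies by a bounded factor on an interval of length $(1+|v|)^{-A}$ around $v$. Together with (ii), this shows that $\rho$ and $\rho'$ decay faster than any power. Also, by (i),
\begin{equation}\label{tail}
\rho(v)\ge\exp\big(-C(1+|v|)^{A+1}\big).
\end{equation}

We work on finite graphs with degrees at most $D$. For a complex potential $w$ with $Y=-\Ima w\ge0$, put
\[
H(w)=\Delta+U-E+w,\qquad G=H(w)^{-1}.
\]
Every matrix that we invert either has strictly negative imaginary part, or is almost surely invertible because its determinant is a nonzero polynomial in the $V_x$. The matrix $G$ is symmetric, and
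\begin{equation}\label{ward}
\Ima G=G^*YG=GYG^* .
\end{equation}
Let $G^{(x)}$ be the Green function with the vertex $x$ deleted, extended by zero. The \emph{self-energy} at $x$ and the wave emitted from $x$ are
\[
\sigma_x=E-U_x+\langle\Delta\delta_x,G^{(x)}\Delta\delta_x\rangle,\qquad g_x=\delta_x-G^{(x)}\Delta\delta_x .
\]
They do not depend on $w_x$, and $H(w)g_x=(w_x-\sigma_x)\delta_x$. We have
\begin{equation}\label{rankone}
G=G^{(x)}+\frac{g_xg_x^T}{w_x-\sigma_x},\qquad \Ima\sigma_x=\sum_{y\ne x}Y_y|g_x(y)|^2 .
\end{equation}
If primes refer to a second potential $w'$, the resolvent identity gives
\begin{equation}\label{difference}
\sigma_x'-\sigma_x=-\sum_{y\ne x}(w_y'-w_y)g_x(y)g_x'(y).
\end{equation}

We first record some a priori bounds. Parts (a) and (b) are standard \cite{am}.

\begin{proposition}\label{apriori}
Let $G=(M+V)^{-1}$, where $M$ is a fixed complex symmetric matrix with $\Ima M\le0$, and $V$ is a real diagonal matrix with independent entries. Suppose that $V_c$ and $V_{c'}$ have densities bounded by $L\ge1$, and let $T\ge1$.

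{\rm(a)} $\bbE\Ima G(c,c)\le\pi L$ and $\bbP(|G(c,c)|>T)\le2L/T$. If $x\ne c$ and $-\Ima M\ge\kappa\,\delta_x\delta_x^T$, then $\kappa\int_\bbR|G(x,c)|^2\,dV_c\le\pi$.

{\rm(b)} $\bbP(|G(c,c')|>T)\le CLT^{-1/2}$.

{\rm(c)} Let $F=Gb$, where $b$ is fixed and has values in a Hilbert space, and let $l$ be a fixed scalar vector. Then
\[
\bbP\big(|l^TG\delta_c|\,|F(c)|>T\,|l^TF|\big)\le CL/T .
\]
\end{proposition}

\begin{proof}
As in \eqref{rankone}, $G(x,c)=g(x)/(V_c-\sigma)$, where $g$ and $\sigma$ do not depend on $V_c$, $g(c)=1$, and $\Ima\sigma\ge\kappa|g(x)|^2$. This gives (a).

For (b) with $c\ne c'$, let $\tilde G$ have $-i$ added to the potential at $c$. Then $G(c,c')=\tilde G(c,c')(1-iG(c,c))$, and (a) applies to both factors.

For (c), $l^TF=(p+qV_c)/(V_c-\sigma)$ with vectors $p,q$ that do not depend on $V_c$. Its derivative in $V_c$ is $-(l^TG\delta_c)F(c)$. Projecting on $q$ gives $|p+qV_c|\ge|q|\,|V_c-v_0|$ for some $v_0\in\bbC$. So the derivative has norm at most $|l^TF|\,(|V_c-v_0|^{-1}+|V_c-\sigma|^{-1})$.
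\end{proof}

We also use the following known result. Here $G_n$ is the Green function of $\Delta+U+V$ restricted to $B(n)$.

\begin{proposition}[{\cite{aizenman}; \cite[Theorems 7.2 and 7.7]{aw}}]\label{correlator}
For every bounded open interval $I$,
\[
\bbE\,\Phi(x,y;I)\le C\liminf_{n\to\infty}\int_I\bbE\,|G_n(x,y;E)|^{1/4}\,dE .
\]
If $\sum_y\Phi(x,y;I)^2<\infty$ for all $x$, then the spectrum in $I$ is pure point.
\end{proposition}

The main estimate is the next theorem, which is proved in Section 3.

\begin{theorem}\label{ohm}
Partition the vertices of a finite connected graph into $\calL$, $\Omega$ and $\calR$, with $\calC=\calC(\calL,\calR)\le1/10$. Let $w=V$ on $\Omega$, and let $w$ be any fixed potential with $Y>0$ on $\calL\cup\calR$. Then
\[
\bbE\sum_{x\in\calL,\ y\in\calR}Y_xY_y|G(x,y)|^2\le C\,\calC .
\]
The constant does not depend on the graph or on $w|_{\calL\cup\calR}$.
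\end{theorem}

By Fatou's lemma we may allow $Y\ge0$ on $\calL\cup\calR$, provided that $G$ exists almost surely. Theorems \ref{localization} and \ref{wire} will follow from this consequence of Theorem \ref{ohm}.

\begin{theorem}\label{green}
There is $c_0>0$ with the following property. In a finite connected graph, let $\{o\}=\Omega_0\subset\Omega_1\subset\dots\subset\Omega_M$ and $N\ge2$ satisfy
\[
\#(\Omega_{i+1}\setminus\Omega_i)\le N,\qquad \calC(\Omega_i,\Omega_{i+1}^c)\le c_0/\log^2N
\]
for $i<M$. Then, for $w=V$ and $y\notin\Omega_M$,
\[
\bbE\,|G(o,y)|^{1/4}\le CN^Ce^{-cM/\log N}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{recurrent}]
Fix a vertex $o$ and a ball $\Omega\ni o$ so large that $\calC=\calC(\{o\},\Omega^c)\le1/10$. Let $\sigma^\eta$ be the self-energy at $o$ for the potential that equals $V$ on $\Omega$ and $V-i\eta$ off $\Omega$. Apply Theorem \ref{ohm} on $B(n)$, with $\calL=\{o\}$, $w_o=-i$ and $\calR=B(n)\setminus\Omega$, and let $n\to\infty$. By \eqref{rankone},
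\[
\bbE\,\frac{\Ima\sigma^\eta}{|i+\sigma^\eta|^2}\le C\,\calC .
\]
We can compute $\sigma^\eta$ by inverting a Schur complement on $\Omega\setminus\{o\}$. The exterior enters it through finitely many entries of the resolvent on $\Omega^c$ at $E+i\eta$. For almost every $(E,\omega)$, these have finite limits as $\eta\downarrow0$, and the limiting Schur complement is invertible. Hence $\sigma^\eta$ has the same limit $\sigma(E+i0)$ as the self-energy of $H_{\omega,\lambda}$ at $E+i\eta$. This limit does not depend on $\Omega$.

By recurrence, $\calC\to0$ as $\Omega$ grows. So for almost every $(E,\omega)$ the number $\sigma(E+i0)$ is real, and then so is $G(o,o;E+i0)=(V_o-\sigma(E+i0))^{-1}$. Thus the spectral measure of $\delta_o$ is almost surely singular, for every $o$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localization}]
Let $r\ge|x|$ and $N=\#B(r)$. The resistance $R$ between $x$ and $B(r)^c$ is at least $R(r)-|x|$. Let $\varphi$ be the voltage of the unit current, so that $\varphi(x)=0$, $\varphi=R$ off $B(r)$, and $\varphi$ is harmonic elsewhere. Put $L=c_0^{-1}\log^2N$ and $\Omega_i=\{x\}\cup\{\varphi<iL\}$ for $i\le M=\lfloor R/L\rfloor$.

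Let $\varphi_i$ be $\varphi$ truncated to $[iL,(i+1)L]$. Summation by parts gives
\[
\calD(\varphi_i)\le\sum_{\text{edges}}\nabla\varphi_i\,\nabla\varphi=L ,
\]
so $\calC(\Omega_i,\Omega_{i+1}^c)\le1/L$. Theorem \ref{green} and Proposition \ref{correlator} now give \eqref{decay}. The hypothesis absorbs the factor $N^C$. It also makes \eqref{decay} summable in $y$, since at most $DN$ vertices have $|y|=r+1$, and $N>r$. So the spectrum is pure point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wire}]
Take $\Omega_0=\{x\}$ and $\Omega_i=\{y:|y_1-x_1|\le iL\}$ for $i\ge1$. Test functions linear in $|y_1-x_1|$ show that the conductances are at most $2W/L$. Theorem \ref{green} applies with $L=\lceil CW\log^2W\rceil$ and $N=(2L+1)W$, and we conclude by Proposition \ref{correlator}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{green}]
Replace $N$ by a fixed large power of itself. We may then assume that $N$ is large, and that any $k=\lceil50\log N\rceil$ consecutive shells $\Omega_{i+1}\setminus\Omega_i$ together have at most $N$ vertices.

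Let $w^i$ equal $V$ on $\Omega_i$ and $-\mathrm{i}$ elsewhere (in this proof $\mathrm{i}$ is the imaginary unit). Let $\sigma_i$ and $g_i$ be the self-energy at $o$ and the wave emitted from $o$ for this potential, and put $X_i=\Ima\sigma_i$. With $s=1/\log N$, we claim that
\begin{equation}\label{contraction}
\bbE\big[X_{j+k}^s\,\big|\,V|_{\Omega_j}\big]\le\tfrac12X_j^s .
\end{equation}
To simplify the indices, relabel $\Omega_{j+i}$ as $\Omega_i$, condition on $V|_{\Omega_0}$, and write $X=X_0$ and $S=\Omega_k\setminus\Omega_0$.

We start with crude bounds. Put $\varepsilon=N^{-36}$. For $1\le i\le k$, let primes refer to the potential obtained from $w^k$ by adding $-\mathrm{i}\varepsilon$ on $\Omega_k\setminus\Omega_i$. In particular $\sigma_k'=\sigma_k$. Define
\[
\Xi_i=\big(2+\max_S|V|\big)\big(1+\|\one_SG_i'^{(o)}\one_S\|\big).
\]
By Proposition \ref{apriori}(b) and assumption (ii), $\bbP(\Xi_i>T)\le CN^3T^{-1/4}$. By \eqref{rankone}, $\|\one_Sg_0\|^2\le X$, and the resolvent identity then gives $\|\one_Sg_i'\|\le\Xi_iX^{1/2}$. So \eqref{difference} yields
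\begin{equation}\label{crude}
|\sigma_k-\sigma_0|\le\Xi_k^2X,\qquad|\sigma_i'-\sigma_k|\le\varepsilon\,\Xi_i\Xi_kX .
\end{equation}
This proves \eqref{contraction} if $X=0$, so assume $X>0$. Outside an event of probability $Ck/N$, all $\Xi_i$ are at most $N^{16}$. Put $r_i=2^{-i}N^{32}X$, and note that $4\varepsilon N^{32}X\le r_k\le N^{-2}X$.

We show by induction that, with high probability,
\begin{equation}\label{induction}
|\sigma_k-\sigma_i|\le r_i,\qquad X_i\le r_i\qquad(0\le i\le k).
\end{equation}
For $i=0$ this is \eqref{crude}. For the step from $i$ to $i+1$, let $z=\Rea\sigma_i-\mathrm{i}r_i$, which depends only on $V|_{\Omega_i}$, and put
\[
\phi(\sigma)=\frac{r_i}{\sigma-z},\qquad\Theta(\sigma)=\frac{r_i\Ima\sigma}{|\sigma-z|^2}.
\]
Starting from $w^{i+1}$, move the potential at each $y\in\Omega_k\setminus\Omega_{i+1}$ from $-\mathrm{i}$ to $V_y-\mathrm{i}\varepsilon$. Do this along a geodesic of the hyperbolic metric $|dw|/|\Ima w|$, at constant speed, during the time $0\le t\le1$. The self-energy $\sigma(t)$ goes from $\sigma_{i+1}$ to $\sigma_{i+1}'$. When $|V|\le N^{16}$ on $S$, all speeds are at most $C\log N$. Then \eqref{difference} and \eqref{rankone} give $|\dot\sigma|\le C\log N\,\Ima\sigma$, so
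\[
|\phi(\sigma_{i+1}')-\phi(\sigma_{i+1})|\le C\log N\int_0^1\Theta(\sigma(t))\,dt .
\]
By \eqref{rankone}, $\Theta(\sigma(t))$ is the sum in Theorem \ref{ohm} for $\calL=\Omega_i$ and $\calR=\Omega_{i+1}^c$, with $w_o=z$. The potentials on $\calL\cup\calR$ do not depend on $V|_{\Omega_{i+1}\setminus\Omega_i}$. Hence $\bbE\,\Theta(\sigma(t))\le Cc_0/\log^2N$ for every $t$. Outside a further event of probability $Cc_0/\log N$, we therefore have
\[
|\phi(\sigma_{i+1}')-\phi(\sigma_{i+1})|\le\tfrac1{100},\qquad\Theta(\sigma_{i+1})\le\tfrac1{100}.
\]
The induction hypothesis and \eqref{crude} give $|\sigma_{i+1}'-z|\le4r_i$. Thus $|\phi(\sigma_{i+1}')|\ge1/4$ and $|\phi(\sigma_{i+1})|\ge1/5$. It follows that $|\sigma_{i+1}-\sigma_{i+1}'|\le r_i/5$ and
\[
X_{i+1}=r_i\,\Theta(\sigma_{i+1})/|\phi(\sigma_{i+1})|^2\le r_i/4 .
\]
Since $|\sigma_{i+1}'-\sigma_k|\le r_i/4$, this is \eqref{induction} for $i+1$.

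So $X_k\le N^{-2}X$ outside an event of probability $p\le Cc_0+Ck/N$. By \eqref{crude}, $\bbE(X_k/X)^{1/10}\le CN^3$, and Jensen's inequality gives $\bbE(X_k/X)^{2s}\le C$. Therefore
\[
\bbE(X_k/X)^s\le e^{-2}+Cp^{1/2}\le\tfrac12
\]
if $c_0$ is small and $N$ is large. This proves \eqref{contraction}.

Return to the original labels, and let $n=\lfloor M/k\rfloor$. If $n=0$, the theorem follows from Proposition \ref{apriori}(b), so let $n\ge1$. Since $X_0\le D$, \eqref{contraction} gives $\bbP(X_{nk}>e^{-n})\le Ce^{-n/2}$. Put $\psi=g_{nk}\one_{\Omega_{nk}}$. Then
\[
H(V)\psi=(V_o-\sigma_{nk})\delta_o+b ,
\]
where $b$ is supported on the endpoints of the edges leaving $\Omega_{nk}$. These edges start in the last shell, so there are at most $CN$ such endpoints. Off $\Omega_{nk}$ we have $|g_{nk}|^2\le X_{nk}$. This bounds $b$ at the inner endpoints. At the outer endpoints we use the equation for $g_{nk}$, and we get $|b|\le CX_{nk}^{1/2}$ everywhere. As $\psi(y)=0$,
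\[
|G(o,y)|\le\frac{CX_{nk}^{1/2}}{|V_o-\sigma_{nk}|}\sum_{c\in\operatorname{supp}b}|G(y,c)| .
\]
Here $\sigma_{nk}$ is independent of $V_o$. Outside an event of probability $CNe^{-n/16}$, the denominator is at least $e^{-n/8}$ and each term of the sum is at most $e^{n/8}$, so $|G(o,y)|\le CNe^{-n/4}$. On the exceptional event we use H\"older's inequality and $\bbE|G(o,y)|^{3/8}\le C$.
\end{proof}

\section{Proof of Theorem \ref{ohm}}

Let $u_0$ be the minimizer in the definition of $\calC$, and let $u=\min(1,(3u_0-1)_+)$. Then $\calD(u)\le9\,\calC$. Let $\Lambda$ be the set of endpoints of the edges on which $u$ is not constant. Across any edge $u_0$ changes by at most $10^{-1/2}$. Hence $1/100\le u_0\le99/100$ on $\Lambda$, and in particular $\Lambda\subset\Omega$.

For a potential with $Y>0$ everywhere, define
\[
e_x=\sum_yY_y|G(x,y)|^2(u(y)-u(x))^2,\qquad Q=\sum_xY_xe_x .
\]
The sum in Theorem \ref{ohm} is at most $Q$. We write $e_x(z)$ for $e_x$ when $w_x$ is replaced by $z$, and similarly $Q(z)$ when the site is understood. By \eqref{ward},
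\begin{equation}\label{trivial}
e_x\le\Ima G(x,x)\le|G(x,x)|\le1/Y_x .
\end{equation}
The matrix $J=[u,\Delta]$ is real and antisymmetric, and $[u,G]=-GJG$. With $P=\Ima G$ we get
\begin{equation}\label{kubo}
Q=\|Y^{1/2}GJGY^{1/2}\|_{HS}^2=\tr(PJPJ^T).
\end{equation}
If $Y\ge\eta$ on $\Lambda$, then \eqref{ward} gives $\|Y^{1/2}G\one_\Lambda\|^2\le1/\eta$, so
\begin{equation}\label{initial}
Q\le\eta^{-2}\|J\|_{HS}^2\le18\,\eta^{-2}\calC .
\end{equation}
We shall start from such a potential and deform it to $V$, in such a way that $\bbE Q$ stays of order $\calC$. The first two lemmas describe the effect of a change at one site.

\begin{lemma}\label{onesite}
Fix $x$ and the potential off $x$. Put $\zeta(z)=(z-\sigma_x)^{-1}$, so that $e_x(z)=\hat e\,|\zeta(z)|^2$ with $\hat e$ independent of $z$. There is $\alpha\in\bbC$, independent of $z$, such that $|\alpha|\le\hat e$ and
\begin{equation}\label{derivative}
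\partial Q/\partial Y_x\ge2\Rea(\alpha\zeta^2).
\end{equation}
For every probability measure $\nu$ on the lower half-plane,
\begin{equation}\label{closing}
\int Q\,d\nu-Q(z)\le6\,\hat e\,\Big|\int\zeta\,d\nu-\zeta(z)\Big| .
\end{equation}
In particular, $|Q(z)-Q(z')|\le6\int e_x\,|dz|$ along any path from $z$ to $z'$.
\end{lemma}

\begin{proof}
Subtract a constant from $u$ so that $u(x)=0$, and write $g=g_x$. Then $\hat e=\sum_yY_yu(y)^2|g(y)|^2$. Since $Jg=-H(w)(ug)$ and $ug$ vanishes at $x$, we have $G^{(x)}Jg=-ug$. Let $P_0=\Ima G^{(x)}$, a real nonnegative matrix, and put $\alpha=(Jg)^TP_0Jg$. By \eqref{ward}, $|\alpha|\le\langle Jg,P_0Jg\rangle=\hat e$.

Next, $g^TJg=0$ by antisymmetry. From $H(w)^*g=(w_x-\sigma_x)\delta_x+2iYg$ we get $\langle g,Jg\rangle=2i\beta$, where $\beta=\sum_yY_yu(y)|g(y)|^2$. By the Cauchy--Schwarz inequality, $\beta^2\le\hat e\Ima\sigma_x$. Inserting $P=P_0+\Ima(\zeta gg^T)$ in \eqref{kubo} gives
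\[
Q(z)=\tr(P_0JP_0J^T)+2\Ima(\alpha\zeta)-2\beta^2|\zeta|^2 .
\]
Now \eqref{derivative} follows from $\partial\zeta/\partial Y_x=i\zeta^2$ and $\Ima\zeta>0$. For \eqref{closing}, put $\mu=\int\zeta\,d\nu$ and use
\[
|\zeta(z)|^2-\int|\zeta|^2d\nu\le|\zeta(z)|^2-|\mu|^2\le2|\zeta(z)|\,|\mu-\zeta(z)|
\]
together with $|\zeta(z)|\Ima\sigma_x\le1$. The last assertion is the case of a point mass, since $\zeta'=-\zeta^2$.
\end{proof}

\begin{lemma}\label{cauchy}
For $0<\gamma<1$ there is a probability density $\nu_\gamma$ on $[-1,1]$, with supremum and total variation at most $C/\gamma$, such that
\[
\Big|\int\frac{\nu_\gamma(v)\,dv}{v-\sigma}-\frac1{-i\gamma-\sigma}\Big|\le\frac{C\gamma}{(1+|\sigma|)^2},\qquad\Ima\sigma>0 .
\]
\end{lemma}

\begin{proof}
For the Cauchy density $p(v)=\gamma/(\pi(v^2+\gamma^2))$ the left side is zero. Take an even smooth cutoff $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ near $0$. Let $\nu_\gamma=\chi p+c_\gamma\chi$, where $c_\gamma=O(\gamma)$ normalizes the mass. Then $\nu_\gamma-p$ is $O(\gamma)$ in $L^1$ and in $C^1$, which gives the bound for $|\sigma|\le2$. For $|\sigma|\ge2$, both terms equal $-1/\sigma+O(\gamma|\sigma|^{-2})$, because $\nu_\gamma$ is even and has second moment $O(\gamma)$.
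\end{proof}

The next two lemmas concern a ball $B=B(x,r)\subset\Omega$, with the potential off $B$ fixed. They are uniform in that potential. Define
\[
f(y)=\big(G(y,y')\,Y_{y'}^{1/2}\,(u(y')-u(x))\big)_{y'\notin B}\in\ell^2(B^c),
\]
and write $|f(y)|$ for its norm. The function $H(w)f$ vanishes on $B$ and does not depend on $w|_B$. Let $f^y$ be $f$ with $w_y$ replaced by $-i$, and let $f^B$ be $f$ with $w$ replaced by $-i$ on all of $B$. The number
\[
a^2=\sum_{y\in B}|f^B(y)|^2
\]
depends only on the potential off $B$. If $\delta$ is the oscillation of $u$ on $B$, then for $y\in B$
\begin{equation}\label{ef}
e_y\le2|f(y)|^2+2\delta^2\Ima G(y,y),\qquad|f(y)|^2\le2e_y+2\delta^2\Ima G(y,y).
\end{equation}

We call $w_y$ \emph{$L$-regular} in either of two cases. In the first, $w_y=V_y-i\eta_y$, where $0<\eta_y\le1$ is fixed and $V_y$ has a density bounded by $L/(1+v^2)$. In the second, $w_y$ is a constant with $|w_y|\le L$ and $Y_y\ge1/L$.

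\begin{lemma}\label{compare}
Suppose that the $w_y$, $y\in B$, are independent. With $C$ depending also on $r$:

{\rm(a)} If $w$ is $L$-regular on $B\setminus B(x,r-2)$, then $\bbE\,Y_y|f(y)|^2\le CL^3a^2$ for $y\in B(x,r-2)$.

{\rm(b)} If $w$ is $L$-regular on $B$, then $a^2\le CL^6\sum_{y\in B}\bbE|f^y(y)|^2$.
\end{lemma}

\begin{proof}
(a) Let $\psi$ be $f^B$ set to zero on $B(x,r-1)$. Then $b=H(w)(\psi-f)$ is supported on $B\setminus B(x,r-2)$, and $|b(c)|\le C(1+|w_c|)a$. We have $f(y)=-\sum_cG(y,c)b(c)$. For a random $w_c$, Proposition \ref{apriori}(a) gives $\bbE\,(1+|w_c|)^2Y_y|G(y,c)|^2\le CL$. For a constant $w_c$ we use $Y_y|G(y,c)|^2\le\Ima G(c,c)\le L$.

(b) By Proposition \ref{apriori}(a) and \eqref{trivial}, with probability at least $1/2$ all $|w_y|$ and $|G(y,y)|$, $y\in B$, are at most $CL$. By \eqref{ward}, the Green function of the potential defining $f^B$ has norm at most $1$ when compressed to $B$. So on this event the resolvent identity gives $a\le CL\|\one_Bf\|$. Finally, $f(y)=(1-(i+w_y)G(y,y))f^y(y)$.
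\end{proof}

We now build the cavities. Given an integer $m\ge A+1$ and a large $h$, put
\[
I=[h,h+h^{-2m}],\qquad\gamma=h^{-3m/2},\qquad K=h^{12(A+2)} .
\]
Let $B=B(x,2m+2)$ and $W=B(x,m)\setminus\{x\}$, and fix numbers $0<\eta_y\le h^{-2m}$ for $y\in B$. Call $V_y$ \emph{plain} if its density is at most $2\rho$ everywhere and at least $\rho/2$ on $[-1,1]$. We compare two ensembles of independent potentials $w_y=V_y-i\eta_y$ on $B$.
\begin{itemize}
\item In the \emph{generic} ensemble, all $V_y$ are plain.
\item In the \emph{cavity} ensemble, $V_y\in I$ on the wall $W$, and $V_y$ is plain on $B\setminus B(x,m)$. At the center, $w_x=v_x-i\gamma-i\eta_x$.
\end{itemize}
The real number $v_x$ is the self-energy at $x$ in the graph $B(x,m)$ with $w\equiv h$ on $W$. It satisfies $|v_x|\le C$.

The next lemma says that waves are strongly amplified in at least one of the two ensembles.

\begin{lemma}\label{cavity}
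There is $m$, depending only on $A$ and $D$, such that for all large $h$
\[
\bbE_{\rm gen}|f^x(x)|^2\le CK^{-1/4}\Big(a^2+\bbE_{\rm gen}\|\one_Bf\|^2+\bbE_{\rm cav}|f(x)|^2\Big).
\]
\end{lemma}

\begin{proof}
Constants may depend on $m$, but $C_1$ and $C_2$ below will not. Denote the left side by $2\theta^2$, and let $\mathcal A$ be the event $|f^x(x)|\ge\theta$ in the generic ensemble.

\emph{Case 1: $\bbP(\mathcal A)<1/K$.} Put $\Upsilon=1+\max_B|V|$. Let $G^x$ be the Green function with $w_x=-i$. Then $f^x-f^B=G^xb$, where $b$ is supported on $B$ and $\|b\|\le C\Upsilon a$. By \eqref{ward}, $|(G^xb)(x)|^2\le\Ima\langle b,G^xb\rangle$. Hence
\[
|f^x(x)|^2\le C\Upsilon a\,(a+\|\one_Bf^x\|).
\]
By H\"older's inequality,
\[
\theta^2\le\bbE\,\one_{\mathcal A}|f^x(x)|^2\le CK^{-1/4}\big(a^2+\bbE\|\one_Bf^x\|^2\big).
\]
It remains to replace $f^x$ by $f$. Let $f_z$ be $f$ with $w_x=z$. By \eqref{rankone}, $(z-\sigma_x)f_z$ is affine in $z$. Take $z_1\in[-1,-\frac12]-i\eta_x$ and $z_2\in[\frac12,1]-i\eta_x$. As $|z_j-\sigma_x|\le C|i+\sigma_x|$, we get $\|\one_Bf^x\|\le C\|\one_Bf_{z_1}\|+C\|\one_Bf_{z_2}\|$. Averaging over $z_1$ and $z_2$ gives $\bbE\|\one_Bf^x\|^2\le C\,\bbE\|\one_Bf\|^2$.

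\emph{Case 2: $\bbP(\mathcal A)\ge1/K$.} We show that $\bbE_{\rm cav}|f(x)|^2\ge K\theta^2$. Couple the ensembles so that they agree off $B(x,m)$. Let $S$ be the sphere of radius $m+1$ about $x$. In the cavity ensemble, let $F$ be $f$ with the vertex $x$ deleted. Since the wall is high, $|F|\le\max_S|F|$ on $W$.

Set $F$ to zero on $B(x,m)$ and use it as a trial function for the generic $f^x$, as in Lemma \ref{compare}(a). This gives
\[
|f^x(x)|\le C\max_S|F|\ \sum_c|G^x(x,c)| ,
\]
where $f^x$ and $G^x$ are generic and $c$ runs over the spheres of radii $m$ and $m+1$. By Proposition \ref{apriori}(a), each $|G^x(x,c)|$ is at most $K$ outside an event of probability $CK^{-2}$. Thus in the cavity ensemble
\begin{equation}\label{arrives}
\bbP\big(\max_S|F|\ge\theta K^{-2}\big)\ge\frac2{3K}.
\end{equation}

From now on we work in the cavity ensemble, conditioned on $V|_W$ where convenient. Eliminate $W$ by a Schur complement. This adds entries $-k(y,y')$, for $y,y'\in\{x\}\cup S$, to the rest of the matrix. By the Neumann series, $k(y,y')$ is a sum over the paths from $y$ to $y'$ with interior in $W$. A path with $n\ge1$ interior vertices has weight $(-1)^{n-1}\prod(w_c+U_c-E)^{-1}$. The shortest paths from $x$ to $b\in S$ have $n=m$, and their weights agree to leading order. So $|k|\le C/h$, and for $b,b'\in S$
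\begin{equation}\label{couplings}
ch^{-m}\le|k(x,b)|\le Ch^{-m},\qquad|k(b,b')|\le Ch^{1-d(b,b')} .
\end{equation}
Let $l=k(x,\cdot)\one_S$, and let $\tilde G$ be the Green function of the reduced matrix with $x$ deleted. Then
\[
\sigma_x=v_x+O(h^{-2m})+l^T\tilde Gl,\qquad f(x)=\frac{l^TF}{w_x-\sigma_x}.
\]
Put $g=\tilde Gl$ and $T=K^4$. We shall use Proposition \ref{apriori}(b),(c) at plain sites, for $\tilde G$ and for versions of it with some sites deleted, and also the bound $|V_y|\le T$. There are at most $C$ such uses, and each fails with probability at most $CK^{-2}$. By \eqref{arrives}, with probability at least $1/(2K)$ they all hold and $\max_S|F|\ge\theta K^{-2}$. We work on this event.

We claim that
\begin{equation}\label{emitted}
|g(b)|\ge h^{-m-C_1}\quad\text{for every }b\in S.
\end{equation}
Fix an integer $j$, depending only on $A$, with $h^{-j}T\le1/h$. Delete, one at a time, the neighbors of $b$ off $W$ and the other sites of $S$ within distance $j$ of $b$. There are at most $D^{j+1}$ of these. Deleting a site $c$ changes $g(b)$ to
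\[
g(b)-\tilde G(b,c)g(c)/\tilde G(c,c),
\]
where $\tilde G$ and $g$ refer to the current matrix. By Proposition \ref{apriori}(c), $|\tilde G(b,c)g(c)|\le T|g(b)|$. The Schur formula for $1/\tilde G(c,c)$ involves only $V_c$, bounded couplings, and Green function entries between plain sites of $B(x,m+3)$. So $|1/\tilde G(c,c)|\le CT$. Thus each deletion increases $|g(b)|$ by a factor of at most $CT^2$.

After the last deletion, the new function $g'$ satisfies
\[
(w_b+U_b-E-k(b,b))\,g'(b)=k(x,b)+\sum_{b'\in S,\ d(b,b')>j}k(b,b')g'(b').
\]
Here $|g'(b')|\le CTh^{-m}$, so the sum is $O(h^{-m-1})$ by \eqref{couplings}. Hence $|g'(b)|\ge ch^{-m}/T$, and \eqref{emitted} follows.

Choose $b\in S$ with $|F(b)|\ge\theta K^{-2}$. Proposition \ref{apriori}(c) and \eqref{emitted} give
\[
|l^TF|\ge T^{-1}|g(b)|\,|F(b)|\ge h^{-m-C_2}\theta .
\]
Also $|\sigma_x-v_x|\le CTh^{-2m}\le\gamma$ if $m$ is large, so $|w_x-\sigma_x|\le3\gamma$. Therefore
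\[
\bbE_{\rm cav}|f(x)|^2\ge\frac{h^{m-2C_2}\theta^2}{18K}\ge K\theta^2
\]
when $m$ is large in terms of $A$ and $C_2$.
\end{proof}

We fix this $m$ and define the deformation. Its parameter is $s\ge s_0$, where the constant $s_0$ is large. Give $x\in\Omega$ the \emph{level} and the absorption
\[
\ell_x=s+2\log(2D)\,d(x,\Lambda),\qquad\eta_x=e^{-\ell_x}.
\]
Both change by bounded factors over bounded distances. Put $r_1=3m+4$, and call $x$ \emph{interior} if $B(x,r_1)\subset\Omega$.

Let $h_n=2^n$ and $b_n=h_n^{A+2}$. Let $I_n$, $\gamma_n$ and $v_{n,x}$ be the cavity parameters for $h=h_n$, and put $\nu_{n,x}=\nu_{\gamma_n}(\cdot-v_{n,x})$. Let $\chi_n$ equal $1$ on $[b_n/2+1,b_{n+1}]$, vanish off $[b_n/2,b_{n+1}+1]$, and be linear in between. The probability of a cavity of the $n$th kind at level $\ell$ will be
\[
\tau_n(\ell)=\chi_n(\ell)\min\big(e^{-b_n/2},\,e^{-\ell}/\gamma_n\big).
\]
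At each level only boundedly many $\tau_n$ are nonzero, and for these $\ell$ is comparable to $h_n^{A+2}$. Moreover,
\begin{equation}\label{schedule}
-2e^{-\ell}/\gamma_n\le\tau_n'(\ell)\le Ce^{-\ell},\qquad\gamma_n\tau_n(\ell)=e^{-\ell}\quad\text{for }b_n\le\ell\le b_{n+1}.
\end{equation}

For interior $x$, let $\mathcal W_{n,x}$ be the event that $V_y\in I_n$ for all $y\in B(x,m)\setminus\{x\}$. Put $p_{n,x}=\tau_n(\ell_x)/\bbP(\mathcal W_{n,x})$. By \eqref{tail}, $\bbP(\mathcal W_{n,x})\ge\exp(-Ch_n^{A+1})$, so $p_{n,x}\le e^{-\ell_x/2}$. Given $V$, mark the interior sites independently, giving $x$ the mark $n$ with probability $p_{n,x}\nu_{n,x}(V_x)/\rho(V_x)$. Thus $x$ has the mark $n$ with probability $p_{n,x}$, and then $V_x$ has density $\nu_{n,x}$.

We say that $x$ is \emph{$n$-active} if it has the mark $n$ and $\mathcal W_{n,x}$ occurs. This has probability $\tau_n(\ell_x)$. The potential on $\Omega$ is
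\[
w_x=\begin{cases}v_{n,x}-i\gamma_n-i\eta_x&\text{if $x$ is $n$-active,}\\ V_x-i\eta_x&\text{otherwise.}\end{cases}
\]
On $\calL\cup\calR$ it keeps its given values.

Each $y\in\Omega$ is assigned a \emph{type}. It is the mark of $y$, if there is one. It is ``wall $n$'' if $V_y\in I_n$ and $b_n/4\le\ell_y\le2b_{n+1}$. Otherwise it is ``plain''. The types of different sites are independent, and together they determine which sites are active. Given all types, the $w_y$ are independent and $\ell_y^C$-regular. At a site of plain type, $V_y$ is plain in the sense above and $w_y$ is $C$-regular. By (ii), the probability that $y$ is not plain is smaller than any given negative power of $\ell_y$, once $s_0$ is large.

Write $\bar e_y=\bbE\,e_y(-i)$. For interior $x$, let $d_x$ be the squared oscillation of $u$ on $B(x,r_1)$, and put
\[
\calE_x=d_x+\sum_{y\in B(x,r_1)}\bar e_y .
\]
For the other $x\in\Omega$, put $d_x=\calE_x=1$.

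\begin{lemma}\label{local}
{\rm(a)} For $x\in\Omega$ and $\Ima z<0$,
\[
|\Ima z|\ \bbE\big[e_x(z)\,\big|\,\text{the types in }B(x,m)\big]\le C\calE_x .
\]
{\rm(b)} If $x$ is interior and $b_n\le\ell_x<b_{n+1}$, then
\[
\bar e_x\le Cd_x+C\ell_x^{-3}\Big(\calE_x+\sum_{y\in B(x,r_1)}\bbE\,e_y+\bbE[e_x\mid x\text{ is $n$-active}]\Big).
\]
\end{lemma}

\begin{proof}
If $x$ is not interior, (a) is \eqref{trivial}. So let $x$ be interior, and write $\ell=\ell_x$ and $B=B(x,2m+2)$.

Let $y,c\in B$. The type of $c$ affects $w$ only within distance $m$ of $c$. So it is independent of the number $a'$ attached to the larger ball $B(x,r_1)$. Apply both parts of Lemma \ref{compare} to that ball, conditionally on all types and with $L=\ell^C$, and use \eqref{ef} and \eqref{trivial}. We obtain
\begin{equation}\label{rare}
\begin{split}
\bbE\big[\one_{c\text{ not plain}}\,e_y(-i)\big]&\le\ell^C\,\bbP(c\text{ not plain})\,(\bbE a'^2+d_x)\\
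&\le\ell^{C'}\bbP(c\text{ not plain})\,\calE_x .
\end{split}
\end{equation}
This is smaller than $\calE_x$ times any given negative power of $\ell$.

Now let $a$ be attached to $B$. Let $L=C$ if all sites of $B\setminus B(x,m)$ are plain, and $L=\ell^C$ otherwise. Apply Lemma \ref{compare}(b) conditionally on all types. The constant there is bounded when all of $B$ is plain, and the remaining configurations are handled by \eqref{rare}. This gives
\begin{equation}\label{amplitude}
\bbE\,L^3a^2\le C\calE_x .
\end{equation}
Neither $L$ nor $a$ depends on the types in $B(x,m)$. So (a) follows from Lemma \ref{compare}(a), \eqref{ef} and \eqref{amplitude}.

For (b), let $\mathcal N$ be the event that all sites of $B\setminus B(x,m)$ are plain. Given $\mathcal N$, the potential off $B$ is independent of all variables in $B$. If $B(x,m)$ is also plain, we have the generic ensemble on $B$. If instead $x$ is $n$-active, we have the cavity ensemble with $h=h_n$. We average Lemma \ref{cavity} over the potential off $B$, given $\mathcal N$, noting that $K^{1/4}\ge c\ell^3$.

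By \eqref{ef} and \eqref{rare}, $\bar e_x$ is at most $Cd_x+\ell^{-3}\calE_x$ plus twice the averaged left side. For the right side, recall that $B$ is entirely plain with probability at least $1/2$. The first term is at most $C\calE_x$ by \eqref{amplitude}. The second is at most $Cd_x+C\sum_{y\in B}\bbE e_y$, by \eqref{ef} and Proposition \ref{apriori}(a). The third is at most $2\,\bbE[e_x\mid x\text{ is $n$-active}]$, because $|f(x)|^2\le e_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ohm}]
Let $q(s)=\bbE Q$. This function is locally Lipschitz. The joint law of $V_x$ and the mark of $x$ is affine in the $p_{n,x}$. Neither the mark of $x$, nor the value of $V_x$ within the support of $\nu_{n,x}$, affects the potential at any other site. Hence, for almost every $s$,
\begin{equation}\label{flow}
q'(s)=-\sum_{x\in\Omega}\eta_x\,\bbE\frac{\partial Q}{\partial Y_x}+\sum_{x\text{ interior}}\sum_n\tau_n'(\ell_x)\,\bbE\big[Z_{n,x}\,\big|\,\mathcal W_{n,x}\big],
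\end{equation}
where, with $Q(z)$ referring to the site $x$,
\[
Z_{n,x}=Q(v_{n,x}-i\gamma_n-i\eta_x)-\int Q(v-i\eta_x)\,\nu_{n,x}(v)\,dv .
\]
We show that each $x$ contributes at most $C\eta_x\ell_x\calE_x$ to \eqref{flow}.

For the first sum, condition on the types and use \eqref{derivative}. Suppose that $x$ is not active, and let $\varrho$ be the conditional density of $V_x$. Since $\zeta^2=-\zeta'$, we may integrate $\zeta(v-i\eta_x)^2-\zeta(v-i)^2$ by parts. This gives
\[
\Big|\int\alpha\,\zeta(v-i\eta_x)^2\varrho(v)\,dv\Big|\le\iint_{\eta_x}^1e_x(v-i\kappa)\,d\kappa\,|d\varrho|(v)+\int e_x(v-i)\varrho(v)\,dv .
\]
By Lemma \ref{local}(a), the conditional mean of the right side, given the types in $B(x,m)$, is at most $C(\ell_x\int|d\varrho|+1)\calE_x$. The mean of $\int|d\varrho|$ over the type of $x$ is bounded, because $\rho$ has bounded variation and $p_{n,x}/\gamma_n\le1$. If $x$ is $n$-active, we use $|\alpha\zeta^2|\le e_x$. By Lemma \ref{local}(a), this case adds at most $C\tau_n(\ell_x)\calE_x/\gamma_n\le C\calE_x$ to the mean.

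For the second sum, suppose first that $\tau_n'\ge0$. Join $v_{n,x}-i\gamma_n-i\eta_x$ to $v-i\eta_x$ by two vertical segments and a segment of the line $\Ima z=-1$. Lemmas \ref{onesite} and \ref{local}(a) bound the conditional mean of $|Z_{n,x}|$ by $C\ell_x\calE_x$, and $\tau_n'\le C\eta_x$ by \eqref{schedule}. If $\tau_n'<0$, then \eqref{closing} and Lemma \ref{cauchy} give $-Z_{n,x}\le C\gamma_ne_x(-i)$. The conditional mean of this is at most $C\gamma_n\calE_x$, and $|\tau_n'|\le2\eta_x/\gamma_n$. Altogether,
\[
q'(s)\le C\,\mathcal S(s),\qquad\mathcal S(s)=\sum_{x\in\Omega}\eta_x\ell_x\calE_x .
\]

Next we bound $\mathcal S$. Since the weights vary slowly, $\mathcal S\le C\sum_x\eta_x\ell_x(d_x+\bar e_x)$. If $x$ is not interior, then $\bar e_x\le1=d_x$. For interior $x$ we use Lemma \ref{local}(b), with $n=n(x)$ as specified there. By the definition of $Q$ and \eqref{schedule}, each of the sums
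\[
\sum_{y\in\Omega}\eta_y\,\bbE e_y,\qquad\sum_{x\text{ interior}}\eta_x\,\bbE[e_x\mid x\text{ is $n(x)$-active}]
\]
is at most $q$. As $\ell_x\ge s$, we get
\[
\mathcal S\le Cs^{-3}\mathcal S+Cs^{-2}q+C\sum_x\eta_x\ell_xd_x .
\]
For large $s_0$ the first term can be absorbed. Now Gronwall's inequality and \eqref{initial} give
\begin{equation}\label{gronwall}
\sup_{s\ge s_0}q(s)\le C\,\calC+C\sum_{x\in\Omega}d_x\int_{s_0}^\infty\eta_x\ell_x\,ds\le C\,\calC+C\sum_{x\in\Omega}(2D)^{-d(x,\Lambda)}d_x .
\end{equation}

The interior sites contribute at most $C\calD(u)\le C\,\calC$ to the last sum. Let $x$ be any other site of $\Omega$, and put $j=d(x,\Lambda)$. There is a path of length at most $j+r_1$ from $\Lambda$, through $x$, to $\calL\cup\calR$. Along it $u_0$ changes by at least $1/100$. So some edge within distance $j+r_1$ of $x$ has $|\nabla u_0|\ge1/(100(j+r_1))$. For a given $j$, each edge arises in this way from at most $CD^j$ sites. These sites therefore contribute at most
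\[
C\,\calD(u_0)\sum_{j\ge0}(j+r_1)^2D^j(2D)^{-j}\le C\,\calC .
\]
Thus $q(s)\le C\,\calC$ for all $s\ge s_0$.

Finally, let $s\to\infty$. The graph is finite, so the probability that any site is marked tends to zero, and $w|_\Omega\to V|_\Omega$ in probability. The limiting matrix is almost surely invertible. The sum in Theorem \ref{ohm} is at most $Q$ for every $s$, and Fatou's lemma completes the proof.
\end{proof}

\end{document}
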